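\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,latexsym,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SK}{\mathcal{K}}
\newcommand{\ST}{\mathcal{T}}
\newcommand{\SD}{\mathcal{D}}
\newcommand{\SN}{\mathcal{N}}
\newcommand{\SQ}{\mathcal{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ox}{\otimes}
\newcommand{\bd}{\partial}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\fin}{\hfill $\Box$ \vspace{4mm}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
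\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\title[Higher rank Brill-Noether theory in large genus]
{Petri and Lefschetz theorems in higher rank Brill-Noether theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bundles of rank $r$ with $k>r$ sections on a general curve
whose genus is large with respect to $k$. For $r$ and $k$ coprime, the
Brill-Noether locus is empty if its expected dimension $\rho$ is
negative. For $\rho$ up to a fixed fraction of the genus, it is smooth
and projective of dimension $\rho$, it is irreducible when
$\rho>(r-1)(k-r-1)$, and it satisfies a Lefschetz theorem. The starting
point is a Gieseker-Petri theorem for maps to an arbitrary projective
manifold.
\end{abstract}

\maketitle

\section{Introduction}

The varieties of linear systems on a general curve were understood
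around 1980. Griffiths and Harris \cite{GH} found their dimension,
Gieseker \cite{Gi} proved that they are smooth, and Fulton and
Lazarsfeld \cite{FL} proved that they are connected when their dimension
is positive. Their low degree homology and homotopy groups were studied
later by Debarre \cite{Deb} and by Mu\~noz and Presas \cite{MP}. The
topological results rest on the positivity of the dual Picard bundle. Its
curvature is computed in \cite{MP} for all ranks, but the formula has a
commutator term, and positivity is obtained only for line bundles. We
shall extend these theorems to higher rank, for curves of large genus, by
a different route.

Gieseker's theorem says that a map $f$ from a general curve to $\PP^N$
has $H^1(f^*T_{\PP^N})=0$ unless its image lies in a hyperplane. Our
first result replaces $\PP^N$ by any target.

\begin{theorem}\label{petri}
Let $X\subset\PP^N$ be a complex projective manifold and let $A>0$. There
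is an integer $m$ with the following property. If $C$ is a general curve
of genus $g\geq m$ and $f:C\to X$ is any map of degree at most $Ag$, then
either $H^1(C,f^*T_X)=0$, or $f(C)$ lies in a hypersurface of degree at
most $m$ which does not contain $X$.
\end{theorem}

The map is not assumed to be general, or to move at all. Some bound on
its degree is necessary, as one sees on a K3 surface with infinitely many
rational curves.

We apply this to Grassmannians. Let $W(r,d,k)$ be the locus of stable
bundles of rank $r$ and degree $d$ on $C$ with at least $k$ independent
sections. Its expected dimension is
$$
 \rho=r^2(g-1)+1-k(k-d+r(g-1))=kd-r(k-r)(g-1)-k^2+1 .
$$

\begin{theorem}\label{BN}
Let $k>r\geq1$ and let $C$ be a general curve of genus $g\geq g_0(k)$. If
$C$ has a semistable bundle of rank $r$ and degree $d$ with $k$
independent sections, then
$$
 \rho\geq 1-\gcd(r,k)^2 .
$$
\end{theorem}

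Equality holds for sums of $r$ line bundles of the same type with
Brill-Noether number zero. The classical inequality $h^0h^1\leq g$ takes
the following form.

\begin{corollary}\label{product}
Fix $r$ and $\eta>0$. On a general curve of large genus, every semistable
bundle $E$ of rank $r$ and slope at most $(1-\eta)g$ satisfies
$h^0(E)\,h^1(E)\leq r^2g$.
\end{corollary}

The inequality fails for rank two and slope $g-1$, by
\cite[Theorem 1.1]{Zh}. Next we recall the higher rank version of the
varieties of linear systems.

\begin{definition}\label{pair}
A pair of type $(r,d,k)$ is a generically surjective map
$V\ox\SO_C\to E$, where $\dim V=k$ and $E$ is a bundle of rank $r$ and
degree $d$. For $V'\subset V$ let $r(V')$ be the rank of the image of
$V'\ox\SO_C$. The pair is semistable if $r(V')/\dim V'\geq r/k$ for every
$V'\neq0$.
\end{definition}

For $k>r$ coprime, the semistable pairs are the coherent systems which
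are $\alpha$-stable for large $\alpha$. They have a fine projective
moduli space $G(r,d,k)$, see \cite{BGMN,BGMMN}. For $r=1$ it is the
variety $G^{k-1}_d(C)$.

\begin{theorem}\label{smooth}
Let $k>r\geq 1$ be coprime. There is $\epsilon>0$ such that the following
holds for a general curve of large genus whenever $\rho\leq\epsilon g$.
Forgetting $V$ identifies $G(r,d,k)$ with $W(r,d,k)$, and the Petri map
$$
 H^0(E)\ox H^0(E^*\ox K)\to H^0(E\ox E^*\ox K)
$$
is injective for every $E$ in this locus. In particular $W(r,d,k)$ is
smooth and projective, and all its components have dimension $\rho$.
\end{theorem}

\begin{theorem}\label{lef}
Let $k>r\geq 1$ be coprime, let $C$ be a general curve of large genus and
let $d$ be arbitrary.
\begin{enumerate}
\item If $\rho>(r-1)(k-r-1)$ then $G(r,d,k)$ is non-empty and connected.
\item For $i<\min\{\rho/k,\,g/k^2\}-k^2$, the group $H^i(G(r,d,k),\Z)$ is
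free, and its rank is the coefficient of $t^i$ in
$$
 \frac{\prod_{j=1}^r(1+t^{2j-1})^{2g}}
 {\prod_{j=1}^{r-1}(1-t^{2j})\,\prod_{j=2}^{r}(1-t^{2j})\,
  \prod_{j=1}^k(1-t^{2j})}\, .
$$
\end{enumerate}
\end{theorem}

Thus $W(r,d,k)$ is irreducible for $(r-1)(k-r-1)<\rho\leq\epsilon g$. Our
lower bounds for the genus are not effective. We do not decide
connectedness for $0<\rho\leq(r-1)(k-r-1)$, and the method gives homology
but not the fundamental group.

We refer to \cite{Ne} for a survey of higher rank Brill-Noether theory.
The geometry and topology of coherent systems are known mainly for
$k\leq r+1$ \cite{BGMN,BGMMN}. Teixidor constructed components of the
expected dimension \cite{T1}, and proved a Petri theorem in rank two with
canonical determinant \cite{T2}. Bakker and Farkas \cite{BF} found the
sharp Clifford bound in rank two. In arbitrary rank, the best bound known
to us is that of Feyzbakhsh and Li \cite{FeL},
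$h^0<r+gd^2/(4r(g-1)^2)+r/g$. For fixed $k>r$ it forces the slope to be
at least of order $\sqrt g$, while Theorem \ref{BN} forces it to be at
least $(1-r/k)g$. As for Theorem \ref{petri}, Cela and Lian \cite{CL}
proved a Brill-Noether theorem for maps to surfaces. Lehmann, Riedl and
Tanimoto \cite{LRT} used foliations to describe the non-free curves of
fixed genus and large degree on Fano manifolds.

\section{Sections of semistable bundles}

We need a first estimate which improves Clifford's theorem by an
unbounded factor. It comes from the limit multiplicity argument of
DeGeorge and Wallach \cite{DW}.

\begin{proposition}\label{weak}
There is a constant $c$ such that, on the geometric generic curve of
large genus $g$, every semistable bundle $E$ of rank $r$ and slope
$\mu\leq g-1$ has $h^0(E)\leq c\,rg/\log g$.
\end{proposition}

{\bf Proof.} By semistable reduction for bundles \cite{La}, the curves
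having a semistable bundle of given rank and degree with at least a given
number of sections form a closed subset of $M_g$. So it is enough to find
one curve satisfying the bound. In every genus there is a hyperbolic
surface with systole at least $\frac17\log g-O(1)$ \cite{LP,KS}. Take such
a surface and let $R$ be half its systole.

We may assume that $E$ is stable and that $\mu=\kappa(g-1)$ with
$0\leq\kappa\leq1$. By \cite{NS}, $E$ has a metric whose curvature is a
constant scalar multiple of the area form. The ball of radius $R$ at a
point $x$ is the disc $|z|<\tau=\tanh(R/2)$, with area form
$4(1-|z|^2)^{-2}dA$. On it $E$ has a holomorphic frame in which
$|s|^2=(1-|z|^2)^\kappa\sum|s_i|^2$. The mean value inequality gives
$$
 \|s\|^2_{L^2}\geq 4\pi|s(x)|^2\int_0^{\tau^2}\frac{du}{1-u}
 =8\pi\log\cosh(R/2)\,|s(x)|^2
$$
for $s\in H^0(E)$. An orthonormal basis therefore satisfies
$\sum_\alpha|s_\alpha(x)|^2\leq r/(8\pi\log\cosh(R/2))$. Now integrate
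over the curve, whose area is $4\pi(g-1)$. \fin

\section{Proof of Theorem \ref{petri}}\label{sec:petri}

Let $\Bbbk_g$ be an algebraic closure of $\C(M_g)$ and let $C$ be the
generic curve over $\Bbbk_g$. The statements to be proved in this section
and the next are constructible conditions on $M_g$, so we may prove them
for $C$. We always argue by contradiction, starting from counterexamples
in an infinite set of genera. Fix a non-principal ultrafilter on this
set. All objects are sequences indexed by $g$, and assertions about them
are meant for almost all $g$. Limits and the symbols $O(g)$, $o(g)$ refer
to the ultrafilter.

Let $\Bbbk$ be the ultraproduct of the fields $\Bbbk_g$. It is
algebraically closed, and a projective variety $Z$ over $\Bbbk$ is a
sequence of varieties of bounded degree in a fixed projective space. Let
$\SK\supset\Bbbk$ be the field of sequences of rational functions on $C$
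of degree $O(g)$. A $\SK$-point of $Z$ is a map $f:C\to Z$ of degree
$O(g)$. We call $f$ {\em dense\/} if this point lies over the generic
point of $Z$.

For a bundle $E$ of bounded rank put $\nu(E)=\lim\mu(E)/g$. Define
$\nu_{\max}(E)$ and $\nu_{\min}(E)$ in the same way from the extreme
Harder-Narasimhan slopes. They are additive in tensor products. Applying
Proposition \ref{weak} to the Harder-Narasimhan factors, twisted down by a
divisor of degree $o(g)$, and using Serre duality, we get
\begin{equation}\label{small}
 \nu_{\max}(E)\leq1\ \Rightarrow\ h^0(E)=o(g),\qquad
 \nu_{\min}(E)\geq1\ \Rightarrow\ h^1(E)=o(g).
\end{equation}

Let $T$ be the space of derivations of $\Bbbk_g$ over $\C$, and let $\ST$
be the sheaf of $\C$-linear derivations of $\SO_C$. The coboundary of
$$
 0\to T_C\to\ST\to T\ox\SO_C\to0
$$
is the Kodaira-Spencer isomorphism $T\cong H^1(T_C)$. For a subspace
$U\subset T$ let $\ST_U$ be the preimage of $U\ox\SO_C$. Fix a
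non-constant $t\in\SK$, put $\bd=d/dt$, and extend each $v\in T$ to the
function field by $v(t)=0$. These extensions commute with $\bd$ and
respect brackets. They are sections of $\ST(D)$, and so is $\bd$, where
$D=(dt)_0+2(t)_\infty$ has degree $O(g)$. Hence they preserve $\SK$. By a
{\em form\/} we mean a finite sum $\sum a_i\,db_i$ with $a_i,b_i\in\SK$,
where $d$ is the differential over $\C$.

Since $H^1(T_C)\to H^1(\ST)$ is zero, Serre duality shows that any
morphism $\theta:\ST\to K$ vanishes on $T_C$. So $\theta$ is a linear map
$T\to H^0(K)$, and its kernel $T_0$ has codimension at most $g$. We fix
such a $\theta$, possibly zero, and suppose that $\theta_0=\theta/dt$ is
a form.

Call $U\subset T_0$ {\em large\/} if $\dim T_0/U=o(g)$. For a finite
tuple $y$ of elements of $\SK$, let $F_{y,U}$ be the quotient of $\ST_U$
by the subbundle of derivations which kill $y$. Put
$$
 \rk(y)=\min\{\rank F_{y,U}: U \text{ large}\},
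$$
and say that $U$ is {\em adapted\/} to $y$ if the minimum is attained. In
that case any large $U'\subset U$ is adapted too, and
$F_{y,U'}\subset F_{y,U}$ is generically an equality. Our aim is the
following.

\begin{proposition}\label{key}
For every finite tuple $x$ in $\SK$ we have
$\trdeg_{\Bbbk}\Bbbk(x)\leq\rk(x)$.
\end{proposition}

We start with three lemmas.

\begin{lemma}\label{positive}
Let $U$ be adapted to $y$, and let $N$ be the quotient of $F=F_{y,U}$ by
the saturation of the image of $T_C$. Then $\nu_{\min}(N)>1$ if $N\neq0$,
and $h^1(F)\leq\dim T/U+o(g)$.
\end{lemma}

{\bf Proof.} The bundle $N$ is a quotient of $U\ox\SO_C$. Suppose that
its last Harder-Narasimhan quotient $N'$ has $\nu(N')\leq1$. By
\eqref{small} the kernel $U'$ of $U\to H^0(N')$ is large. But $F_{y,U'}$
maps to zero in $N'$, which contradicts that $U$ is adapted. This proves
the first claim, and gives $h^1(N)=o(g)$. Finally, in the exact sequence
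$H^1(T_C)\to H^1(F)\to H^1(N)$ the first map factors through
$H^1(\ST_U)$, so it kills $U$. \fin

Call a form {\em null\/} if it vanishes on $\ST_U$ for some large $U$.

\begin{lemma}\label{frob}
If $\eta$ is null then $d\eta$ vanishes on $\ST_U$ for some large $U$.
\end{lemma}

{\bf Proof.} Let $y$ consist of the functions occurring in $\theta_0$ and
$\eta$. Take $U$ adapted to $y$ with $\eta(\ST_U)=0$. The expression
$\theta([u,u'])$ defines a morphism $\bigwedge^2\ST_U\to K$. It equals
$-d\theta_0(u,u')\,dt$ and vanishes for $u=\bd$, so it factors through
$\bigwedge^2N$. As $2\nu_{\min}(N)>2=\nu(K)$, it is zero. Hence
$[U,U]\subset T_0$.

Now fix $v\in U$. The linear map $w\mapsto d\eta(v,w)=-\eta([v,w])$ on
$U$ takes values in $\eta(T_0)$, a vector space of dimension $o(g)$. So
its kernel $U'$ is large. Also $d\eta(v,\bd)=0$. Thus $d\eta(v,\cdot)$
vanishes on $\ST_{U'}$, and therefore on $\ST_U$, since $U$ is adapted.
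\fin

By Cramer's rule, the linear relations among the $dy_i$ on $\ST_U$, for
$U$ adapted to $y$, have a basis consisting of null forms. Their common
kernel in $T_0$ is the largest subspace adapted to $y$. We denote it by
$U_y$. Note that $U_y\subset U_x$ if $y$ contains $x$. Applying Lemma
\ref{frob} to these forms and to $\theta_0$, we find that
\begin{equation}\label{bracket}
 [\ST_U,\ST_U]\subset\ST_{U_y}\quad\text{for some large }U\subset U_y .
\end{equation}

The next lemma is a version of the argument of Arbarello and Cornalba
\cite{AC} for plane curves.

\begin{lemma}\label{plane}
If $a,b\in\SK$ and $\rk(a,b)\leq1$, then $a$ and $b$ are algebraically
dependent over $\Bbbk$.
\end{lemma}

{\bf Proof.} We may assume that $a$ is not constant. Suppose that
$(a,b):C\to\PP^2$ is birational onto its image. Write the equation of the
image with some coefficient equal to $1$. An adapted subspace has
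dimension at least $2g-o(g)$, so it contains some $v\neq0$. The derivation
$v-(v(a)/\bd a)\bd$ kills $a$ and $b$, so $v$ kills the coefficients of
the equation. Then $v$ kills the field of moduli $\C(M_g)$, which is
absurd. Therefore $C$ is a multiple cover of its image. As $C$ is generic,
the image is rational and the cover has degree at least $g/2$. So the
image has bounded degree. \fin

{\bf Proof of Proposition \ref{key}.} The idea is that a positive
foliation has algebraic leaves, as in the work of Bogomolov and McQuillan
\cite{BM} and of Bost \cite{Bo}.

{\em Step 1. A positive distribution.} For sufficiently small large
subspaces $U$ we define subbundles $\SD_U\subset\ST_U$, compatible with
shrinking $U$, such that
\begin{enumerate}
\item[(a)] if a form vanishes on some $\SD_U$, then its differential
vanishes on some $\SD_{U'}$;
\item[(b)] if $y$ contains a certain tuple $y_0\supset x$ and $U=U_y$,
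then the image $F'$ of $\SD_U$ in $F_{x,U}$ is zero or has
$\nu_{\min}(F')\geq1/3$.
\end{enumerate}

Case I: $\nu_{\min}(F_{x,U_y})\geq1/3$ for all $y\supset x$. Then we take
$\SD_U=\ST_U$, and (a) is Lemma \ref{frob}.

Case II: for some $y_0\supset x$ and $U_0=U_{y_0}$, the bundle
$F_{x,U_0}$ has a quotient bundle $\Lambda$ with $\nu(\Lambda)<1/3$. By
Lemma \ref{positive} we have $-\chi(\Lambda)\leq g+o(g)$, so $\Lambda$ is
a line bundle. The images of $\bd$ and of the elements of $U_0$ are
sections of $\Lambda(D)$, so their ratios lie in $\SK$. By Cramer's rule
the map $\ST_{U_0}\to\Lambda$ is then given, in a rational
trivialization, by a form $\zeta=\sum c_i\,dx_i$. For large $U\subset U_0$
let $\SD_U$ be the kernel of $\ST_U\to\Lambda$.

Suppose that $U$ is adapted to $y\supset x$. The image $F'_y$ of $\SD_U$
in $F_{y,U}$ is the kernel of the non-zero map $F_{y,U}\to\Lambda$. A
quotient bundle $R\neq0$ of $F'_y$ gives a quotient of $F_{y,U}$ with
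Euler characteristic at most $\chi(R)+\chi(\Lambda)$. By Lemma
\ref{positive} this is at least $-g-o(g)$. Hence $\nu(R)>2/3$, which
proves (b).

Now let $y$ contain $x$ and the $c_i$. By \eqref{bracket} we can choose
$U$ adapted to $y$ with $[\ST_U,\ST_U]\subset\ST_{U_0}$. The bracket
induces a morphism $\bigwedge^2\SD_U\to\Lambda$, which is generically
$-d\zeta$. It factors through $\bigwedge^2F'_y$, whose slopes $\nu$ exceed
$4/3$, so it is zero. Any form vanishing on some $\SD_U$ is the sum of a
null form and a multiple of $\zeta$ by an element of $\SK$. So (a) follows
from Lemma \ref{frob}.

{\em Step 2. A differential field.} Let $e$ be the rank of $F'$. It is
$\rk(x)$ in Case I and $\rk(x)-1$ in Case II. Order $x$ so that
$dx_1,\dots,dx_e$ are independent on $\SD_U$. Let $\SK_1$ be the set of
$b\in\SK$ such that
\begin{equation}\label{chain}
 db=\sum_{i=1}^e (D_ib)\,dx_i\quad\text{on some }\SD_U ,
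\end{equation}
for suitable functions $D_ib$. These are unique. They lie in $\SK$,
because $\SD_U$ is generically spanned by derivations preserving $\SK$.
The set $\SK_1$ is a field containing $x$. It also contains $\Bbbk$, since
the derivations killing a given constant have codimension at most one in
$T$. By (a), $\sum d(D_ib)\wedge dx_i$ vanishes on some $\SD_U$. Cartan's
lemma then shows that $D_ib\in\SK_1$ and $D_iD_jb=D_jD_ib$. So the $D_i$
are commuting derivations of $\SK_1$.

Let $\SK_0$ be their field of constants. In Case I it is killed by $\bd$,
so $\SK_0=\Bbbk$. In Case II the differential of each element of $\SK_0$
is a multiple of $\zeta$ on some $\ST_U$, so $\trdeg_\Bbbk\SK_0\leq1$ by
Lemma \ref{plane}. In both cases it remains to prove that
$\trdeg_{\SK_0}\SK_0(x)\leq e$.

{\em Step 3. Counting monomials.} Suppose not. Then for each $m$ there are
$n=\binom{m+e+1}{e+1}$ monomials $w_1,\dots,w_n$ in $x$, of degree at most
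$m$, which are linearly independent over $\SK_0$. By the Wronskian
criterion \cite[Chap.~II, \S1]{Ko} the vectors $(D^Iw_\alpha)_{|I|<n}$ are
linearly independent over $\SK_1$, and hence over any extension. Define
subbundles
$$
 W_j=\Bigl\{(c_\alpha)\in\SO_C^{\oplus n}:\ \sum_\alpha c_\alpha
 D^Iw_\alpha=0\text{ for }|I|<j\Bigr\},
$$
so that $W_0=\SO_C^{\oplus n}$ and $W_n=0$. Let $y$ contain $y_0$ and all
$D^Iw_\alpha$ with $|I|\leq n$, and put $U=U_y$. Then \eqref{chain} holds
on $\SD_U$ for all the functions $D^Iw_\alpha$ with $|I|<n$. For local
sections $(c_\alpha)$ of $W_j$ and $u_1,\dots,u_j$ of $\SD_U$, the chain
rule gives
$$
 \sum_\alpha c_\alpha\,u_1\cdots u_j(w_\alpha)=
 \sum_{i_1,\dots,i_j}u_1(x_{i_1})\cdots u_j(x_{i_j})
 \sum_\alpha c_\alpha D_{i_1}\cdots D_{i_j}w_\alpha .
$$
Let $\Delta$ be the polar divisor of $x$, and let $\varphi$ be a local
equation of $m\Delta$. By the Leibniz rule and the definition of $W_j$, the
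left hand side multiplied by $\varphi$ is
$\sum c_\alpha u_1\cdots u_j(\varphi w_\alpha)$, which is regular. We obtain
an injection
$$
 W_j/W_{j+1}\hookrightarrow (S^jF')^*\ox\SO_C(m\Delta).
$$
Let $n_j$ be the rank of the source and put $A=\lim\deg\Delta/g$. Since
$W_0$ has degree zero, (b) gives $\sum n_j(mA-j/3)\geq0$. So the terms with
$j\leq6mA$ account for at least half of $n=\sum n_j$, and
$$
 \binom{m+e+1}{e+1}\leq2\sum_{j\leq6mA}\rank S^jF'
 =2\binom{\lfloor6mA\rfloor+e}{e}.
$$
This is false for large $m$. \fin

{\bf Proof of Theorem \ref{petri}.} Counterexamples for all $m$ give a
dense map $f:C\to X$ with $H^1(f^*T_X)\neq0$. We show that no such map
exists. By duality there is a non-zero $\xi:f^*T_X\to K$. Since $X$ is
defined over $\C$, we have a differential $df:\ST\to f^*T_X$. Put
$\theta=\xi\circ df$. A fixed rational vector field on $X$ is sent by $\xi$
to a differential with $O(g)$ poles, so $\theta/dt$ is a form. Let $x$ be
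the affine coordinates of $f$. As $df(\ST_{T_0})\subset\ker\xi$, we have
$\rk(x)<\dim X$. But $\trdeg_\Bbbk\Bbbk(x)=\dim X$ because $f$ is dense.
This contradicts Proposition \ref{key}. \fin

When the target is allowed to depend on the curve we have an asymptotic
statement.

\begin{proposition}\label{tangent}
Let $Z$ be a smooth projective variety over $\Bbbk$ of positive dimension,
and let $f:C\to Z$ be dense. Then $\nu_{\min}(f^*T_Z)\geq1$.
\end{proposition}

{\bf Proof.} Take $\theta=0$ and let $x$ be the affine coordinates of $f$.
Choose $U$ adapted to $x$ and killing the finitely many coefficients of
the equations of $Z$. Then $F_{x,U}\subset f^*T_Z$, and the ranks are equal
by Proposition \ref{key}. Lemma \ref{positive} gives $h^1(f^*T_Z)=o(g)$.
Now apply Riemann-Roch to the quotients of $f^*T_Z$. \fin

\section{Application to Brill-Noether theory}

We keep the conventions of Section \ref{sec:petri}. If $f:C\to Z$ is dense,
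we write $z$ for the corresponding $\SK$-point. We begin with a Pl\"ucker
inequality.

\begin{lemma}\label{plucker}
Let $f:C\to Z$ be dense, with $Z$ smooth and projective. Let $\SN$ be a
bundle on $Z$ and let $0\neq P\subset H^0(Z,\SN)$. Denote by
$P_j\subset P\ox\SK$ the space of sections vanishing to order at least $j$
at $z$. Then
$$
 \sum_{j\geq1}\dim P_j\leq\nu_{\max}(f^*\SN)\dim P .
$$
\end{lemma}

{\bf Proof.} Pull back the bundles of principal parts of $\SN$ to $C$. We
see that the $P_j$ define a finite filtration of $P\ox\SO_C$ whose $j$-th
quotient embeds in $f^*(S^j\Omega_Z\ox\SN)$. By Proposition \ref{tangent}
this quotient has $\nu\leq\nu_{\max}(f^*\SN)-j$. The total degree is zero,
and the inequality follows. \fin

\begin{corollary}\label{slopes}
Let $E$ be a bundle of rank $r$, of any degree, and fix $k\geq 1$.
\begin{enumerate}
\item If $h^0(E)\geq k$ then $\nu_{\max}(E)\geq1-r/k$.
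\item If $V\ox\SO_C\to E$ is a semistable pair with $\dim V=k$, then
$\nu_{\min}(E)\geq1-r/k$.
\item If $V\ox\SO_C\to E$ is any pair with $\dim V=k$ and kernel $M\neq0$,
then $\nu_{\min}(M^*)\geq\min_{V'\neq0}r(V')/\dim V'$.
\end{enumerate}
\end{corollary}

{\bf Proof.} (1) We may assume that $\nu_{\max}(E)$ is finite. A
$k$-dimensional space $P$ of sections generates a subsheaf of degree
$O(g)$, which gives a $\SK$-point of a Grassmannian. Let $Z$ be a
resolution of its closure over $\Bbbk$, and let $\SN$ be the universal
quotient. Since $\dim P_1\geq k-r$, the claim follows from Lemma
\ref{plucker}.

(2) Let $E_2$ be a quotient bundle of $E$ of rank $r_2$. The kernel $V'$ of
$V\to H^0(E_2)$ has $r(V')\leq r-r_2$, so
\begin{equation}\label{quot}
 h^0(E_2)\geq kr_2/r .
\end{equation}
Apply (1) to the last Harder-Narasimhan quotient.

(3) Let $M_1\subset M$ be the first Harder-Narasimhan subbundle, and let
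$V'$ be the smallest subspace with $M_1\subset V'\ox\SO_C$. Then
$h^0(M_1^*)\geq\dim V'$ and $\rank M_1\leq\dim V'-r(V')$. Apply (1) to
$M_1^*$. \fin

We now study the case of equality in (1). We use Satake's list
\cite{Sa}, \cite[1.3]{Del}. Let a simple group $S$ act irreducibly on a
space $V'$, and suppose that an element $h$ of its Lie algebra is
diagonalizable on $V'$ with exactly two eigenvalues, $-a$ and $1-a$. Let
$Y$ be the orbit of the first eigenspace in the Grassmannian. It is a
homogeneous projective variety of Picard number one, and the possibilities
are as follows.
$$
\begin{array}{l|l|l|l}
 S & V' & Y & a(1-a)\\ \hline
 SL_n & \text{standard or dual} & \Gr(j,n) & j(n-j)/n^2\\
 SL_{n+1} & \bigwedge^j,\ 2\leq j\leq n-1 & \PP^n & j(n+1-j)/(n+1)^2\\
 Sp_{2n},\ SO_{2n} & \text{standard} & \text{maximal isotropic subspaces} & 1/4\\
 Spin_{n+2} & \text{spin or half-spin} & \text{quadric of dimension } n & 1/4
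\end{array}
$$

\begin{proposition}\label{rigid}
Let $E$ have rank $r$, let $V\subset H^0(E)$ have dimension $k>r$, and put
$a=r/k$. Suppose that $\nu_{\max}(E)\leq1-a$. Then $V\ox\SO_C\to E$ is a
semistable pair. Moreover there is a subspace $V'\subset V$, generating a
subsheaf $E_1$ of rank $a\dim V'$, such that the map defined by
$V'\ox\SO_C\to E_1$ is a dense map $f':C\to Y$, where $(S,V',Y)$ is in the
list.
\end{proposition}

{\bf Proof.} The first claim is Corollary \ref{slopes}(1), applied to the
subsheaves generated by subspaces of $V$. Let $M$ and $E'$ be the kernel and
the image of $V\ox\SO_C\to E$. By parts (2) and (3), and since
$\deg M=-\deg E'$, all the slopes $\nu$ of $E'$ equal $1-a$ and all those
of $M$ equal $-a$.

Filter $V\ox\SK$ by giving weight $-a$ to $M_z$ and weight $1-a$ to the
quotient. This filters every tensor space $V^{\ox i}\ox V^{*\ox j}$. For a
subquotient $R$ of a tensor space, defined over $\Bbbk$, let $w(R)$ be the
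sum of the weights of the induced filtration. The graded piece of weight
$\lambda$ of a tensor space is a bundle on $C$ all of whose slopes $\nu$
are $\lambda$. As $R\ox\SO_C$ has degree zero, it follows that
\begin{equation}\label{weight}
 w(R)\geq0\quad\text{for every subspace $R$ of a tensor space.}
\end{equation}
The tensor spaces themselves have $w=0$.

{\em Step 1. Finding vector fields.} Let $Z_0$ be the closure over $\Bbbk$
of the point $z=[M]$ in the Grassmannian $\Gr$. Take a resolution $Z$ on
which the normal bundle of the smooth part extends to a locally free
quotient $\SN$ of the pull-back of $T_{\Gr}$. The bundle
$f^*T_{\Gr}=M^*\ox E'$ has all its slopes $\nu$ equal to $1$. By
Proposition \ref{tangent} we get $\nu_{\max}(f^*\SN)\leq1$.

Put $\fg=\End V$. The kernel $\fz$ of $\fg\to H^0(Z,\SN)$ is the Lie
algebra of the connected stabilizer $\Gamma$ of $Z_0$. Let $\fq=\fg/\fz$,
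with the filtration $\fq_j$ of Lemma \ref{plucker}. Let
$\fg_1\subset\fg\ox\SK$ be the stabilizer of $M_z$, and put
$\fg_2=\Hom(E'_z,M_z)$. The vector fields in $\fg_j$ vanish to order $j$ at
$z$, so the image $\fq'_j$ of $\fg_j$ lies in $\fq_j$. By \eqref{weight},
$$
 \dim\fq-\dim\fq_1'-\dim\fq_2'=w(\fq)=-w(\fz)\leq0 .
$$
On the other hand $\sum_{j\geq1}\dim\fq_j\leq\dim\fq$ by Lemma
\ref{plucker}. Therefore
$$
 \fq_1=\fq'_1,\qquad \fq_2=\fq'_2,\qquad w(\fz)=0 .
$$
The first equality says that $\fz\ox\SK\to T_zZ_0$ is onto, so $z$ lies in a
dense orbit of $\Gamma$. Next take $h\in\fg_1$ acting by $-a$ on $M_z$ and
by $1-a$ on $E'_z$. It acts on $T_z\Gr$ as a scalar, so its normal
component vanishes to second order at $z$. By the second equality we can
change $h$ by an element of $\fg_2$ so that $h\in\fz\ox\SK$. In particular,
if $R$ is a $\Gamma$-module then $w(R)$ is the trace of $h$ on $R$.

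{\em Step 2. Passing to a simple group.} Call a $\Gamma$-module
{\em balanced\/} if it has $w=0$ and its submodules have $w\geq0$. Duals of
balanced modules are balanced, and so are kernels and images of maps
between them. By \eqref{weight}, submodules of tensor spaces with $w=0$ are
balanced. Thus $\fz$ is balanced. So is the kernel $\fu$ of the trace form
$\fz\to\fz^*$, which is the Lie algebra of the unipotent radical of
$\Gamma$. Then $\fu\ox V^*$ is balanced, and hence so is
$$
 V^{\fu}=\ker(V\to\fu^*\ox V).
$$
This module is non-zero and completely reducible. So $V$ has an irreducible
submodule $V_1$ with $w(V_1)=0$.

The image of $\Gamma$ in $GL(V_1)$ is reductive, and $V_1$ is a tensor
product of irreducible representations of its simple factors. On $V_1$ the
element $h$ is traceless with two eigenvalues, so it belongs to a single
factor $S$. Write $V_1=V'\ox V''$, with $S$ acting irreducibly on $V'$.
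Then $M_z\cap V_1=M'\ox V''$, where $M'$ is the $(-a)$-eigenspace of $h$ on
$V'$. Intersection with $V_1$ is a $\Gamma$-equivariant rational map on
$Z_0$. It therefore sends $z$ to the generic point of an orbit, and this
orbit is the variety $Y$ attached to $(S,V',h)$. It remains to embed $V'$
in $V_1$ by choosing a vector of $V''$. \fin

{\bf Proof of Theorem \ref{BN}.} With $a=r/k$ we have
\begin{equation}\label{rho}
 (\rho-1)/k^2=a\,\mu(E)-a(1-a)(g-1)-1 .
\end{equation}
So counterexamples satisfy $\nu_{\max}(E)\leq1-a$, and Proposition
\ref{rigid} applies. The variety $Y$ is defined over $\C$, so
$H^1(f'^*T_Y)=0$ by Theorem \ref{petri}. The Lie algebra of $S$ injects
into $H^0(f'^*T_Y)$ because $f'$ is dense. The degree of a homogeneous
bundle on $Y$ is proportional to the trace of $h$ on its fibre, and $h$
acts by $1$ on the tangent space and by $1-a$ on the universal quotient.
Hence
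$$
 \frac{\mu(E)}{1-a}\geq\frac{\mu(E_1)}{1-a}=\mu(f'^*T_Y)
 \geq g-1+\frac{\dim S}{\dim Y}.
$$
Let $k_0=k/\gcd(r,k)$ be the denominator of $a$. By \eqref{rho} it is
enough to check that
$$
 a(1-a)\dim S/\dim Y\geq1-1/k_0^2 .
$$
In the first row of the list the left hand side is $1-1/n^2$, and $k_0$
divides $n$. In the second row it is at least $2(n-1)(n+2)/(n+1)^2\geq1$.
In the last two rows $k_0=2$ and $\dim S\geq3\dim Y$. \fin

{\bf Proof of Corollary \ref{product}.} By Corollary \ref{slopes}(1) we
have $h^0(E)\leq r/\eta$ in large genus. If $h^0(E)>r$, apply Theorem
\ref{BN} with $k=h^0(E)$. If $0<h^0(E)\leq r$, then $d\geq0$ and
$h^1(E)\leq rg$ by Riemann-Roch. \fin

{\bf Proof of Theorem \ref{smooth}.} If no $\epsilon$ works, there are
counterexamples with $\lim\rho/g\leq0$, that is, with $\nu(E)\leq1-a$. Take
either a point of $G(r,d,k)$, or a stable bundle with a $k$-dimensional
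space $V$ of sections. In both cases $\nu_{\max}(E)\leq1-a$, using Corollary
\ref{slopes}(2) in the first. By Proposition \ref{rigid} the pair is
semistable, and $V=H^0(E)$ by Corollary \ref{slopes}(1).

The bundle $E$ is stable. Indeed, a proper quotient bundle $E_2$ with
$\mu(E_2)\leq\mu(E)$ would have all its slopes $\nu$ equal to $1-a$. But
\eqref{quot} is strict since $r$ and $k$ are coprime, and this contradicts
Corollary \ref{slopes}(1).

Coprimality also gives $V'=V$ in Proposition \ref{rigid}. Outside the first
row of the list, $\dim V'$ exceeds the denominator of $a$. So $Y$ is the
whole Grassmannian, and Theorem \ref{petri} gives $H^1(M^*\ox E')=0$. As
$E/E'$ is torsion, $H^1(M^*\ox E)=0$. The dual space
$H^0(M\ox E^*\ox K)$ is the kernel of the Petri map. \fin

\section{A Lefschetz theorem}

We return to complex curves. Fix $p\in C$, put $s=k-r$, and write
$G_d=G(r,d,k)$. The map $E\mapsto E(p)$ embeds $G_d$ in $G_{d+r}$. We shall
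show that the complement has no compactly supported cohomology in low
degrees. We first prove a vanishing theorem for the space of all pairs,
using positivity only for their determinants. Then we use Corollary
\ref{slopes} to discard the unstable pairs.

Fix a coefficient field $\F$. Let $\delta(X)$ be the least $i$ with
$H^i_c(X,\F)\neq0$, and put $\delta(\emptyset)=\infty$. We use the
following rules, which come from the long exact sequence and from the Leray
spectral sequence.
\begin{itemize}
\item If $X'\subset X$ is closed, then
$\delta(X)\geq\min\{\delta(X'),\delta(X-X')\}$ and
$\delta(X-X')\geq\min\{\delta(X),\delta(X')\}$.
\item If all the fibres of a map $X\to B$ have $\delta\geq n$, then
$\delta(X)\geq n$.
\item For a fibre bundle $X\to B$ with fibre $\Phi$ and unipotent monodromy
on $H_c^*(\Phi)$, we have $\delta(X)\geq\delta(B)+\delta(\Phi)$. Equality
holds if the monodromy is trivial.
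\end{itemize}

Fix $V=\C^k$. Let $Q_d$ be the space of pairs of type $(r,d,k)$, that is,
the Quot scheme of subsheaves $E^*\subset V^*\ox\SO_C$. Let $Q_d^\circ$ be
the open set where $V\to E_p$ is onto, and let $H_d\subset Q_d^\circ$ be
the space of maps $C\to\Gr$. Put
$$
 x=d-\frac{rs}{r+s}\,g,\qquad\text{so that}\qquad kx=\rho+k^2-1-rs .
$$
The next two lemmas hold for any curve and any $r,s\geq1$. The first uses
the map from Laumon's to Drinfeld's compactification of the space of maps.
For full flags in genus zero, its smallness is due to Kuznetsov \cite{Ku}.

\begin{lemma}\label{affine}
If $r\leq s$ then $\delta(Q^\circ_d)\geq kx$.
\end{lemma}

{\bf Proof.} Take a family of bundles $\mathcal V_b$ over a smooth
connected variety $B$, with surjective Kodaira-Spencer maps and with
$\mathcal V_0=V\ox\SO_C$. The relative Quot scheme $\SQ$ of subsheaves
$E^*\subset\mathcal V_b^*$ is smooth of dimension $\dim B+kd-rs(g-1)$,
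because $H^1(\End\mathcal V_b)$ surjects onto the obstruction space. Let
$\pi$ be the proper map which sends such a subsheaf to
$\det E^*\subset\bigwedge^r\mathcal V_b^*$. It records the saturation of
$E^*$ and the divisor of the torsion of $\mathcal V_b^*/E^*$. The locus
where this torsion has length $n$ has codimension $kn-rn=sn$ in $\SQ$, and
there the fibres of $\pi$ have dimension $(r-1)n\leq sn$. So $\pi$ is
semismall, and $R\pi_*\F[\dim\SQ]$ is perverse.

Let $\Phi$ be a fibre of the evaluation map $Q_d^\circ\to\Gr$ at $p$, and
put $\Psi=\pi(\Phi)$. Then $\Phi=\pi^{-1}(\Psi)$, and $\Psi$ is locally
defined in $\pi(\SQ)$ by $\dim B+rs$ equations. Restriction to the zeros of
one function lowers perverse degrees by at most one \cite[4.1.10]{BBD}.
Hence $R\pi_*\F|_\Psi$ lies in perverse degrees at least $kd-rsg=kx$.

We claim that $\Psi$ is affine. Let $\mathcal E$ be a Picard bundle of large
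degree on the Jacobian, normalized at $p$. Its dual is ample \cite{FL}.
Twisting by a multiple of $p$ embeds the space of non-zero maps
$\bigwedge^rV\ox\SO_C\to L$, with $\deg L=d$, as a closed subset of the space
of lines in $\bigwedge^rV^*\ox\mathcal E$. On this subset the Pl\"ucker
coordinates at $p$ are sections of the ample bundle $\SO(1)$, and $\Psi$ is
closed in the set where one of them is non-zero. This proves the claim.
Artin's vanishing theorem \cite[4.1]{BBD} now gives $\delta(\Phi)\geq kx$.
\fin

Call a pair with kernel $M$ {\em degenerate\/} if $M$ contains a non-zero
constant subbundle of $V\ox\SO_C$, or is contained in a proper one. Such
pairs are unstable, and they form a closed set.

\begin{lemma}\label{degenerate}
We have $\delta(Q_d^\circ)\geq x$, and the set of degenerate pairs in
$Q_d^\circ$ has $\delta\geq x+g/k^2$.
\end{lemma}

{\bf Proof.} Stratify $Q_d^\circ$ by the length $n$ of the cokernel of
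$V\ox\SO_C\to E$. Holomorphic bundles on $C-p$ are trivial, also locally in
families. So the $n$-th stratum is a fibre bundle over $H_{d-n}$, and its
fibre is the space $\Sigma_n$ of length $n$ quotients of $\SO^{\oplus r}$ on
$C-p$. This is smooth of dimension $rn$, and it is proper over the affine
variety $(C-p)^{(n)}$, with fibres of dimension $(r-1)n$. Its cohomology
therefore vanishes above degree $n+2(r-1)n$, and $\delta(\Sigma_n)\geq n$ by
Poincar\'e duality. Changes of frame act on each fibre of
$\Sigma_n\to(C-p)^{(n)}$ through a connected group. By the Leray spectral
sequence, the monodromy on $H_c^*(\Sigma_n)$ is unipotent.

We claim that $\delta(H_d)\geq x$. Passing to the dual Grassmannian, we may
assume for this that $r\leq s$. By induction on $d$, the strata with
$n\geq1$ have $\delta\geq(x-n)+n$. Also
$\delta(Q_d^\circ)\geq\max\{kx,0\}\geq x$ by Lemma \ref{affine}. The claim
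follows. The same stratification then gives $\delta(Q_d^\circ)\geq x$ for
all $r$ and $s$.

The degenerate maps in $H_d$ are stratified by the dimensions of the largest
$V'$ and the smallest $V''$ with
$V'\ox\SO_C\subset M\subset V''\ox\SO_C$. Each stratum fibres over a flag
manifold. The fibre is the space of non-degenerate maps of degree $d$ to a
Grassmannian of $V''/V'$, of type $(r',s')\neq(r,s)$ with $r'\leq r$ and
$s'\leq s$. We have
$$
 \frac{r's'}{r'+s'}\leq\frac{rs}{r+s}-\frac1{k^2},
$$
where the left hand side is read as zero for constant maps. By induction on
$k$, the degenerate maps have $\delta\geq x+g/k^2$ and the non-degenerate
ones have $\delta\geq x$. The stratification by $n$ transfers the first
bound to the degenerate pairs in $Q_d^\circ$. \fin

The next lemma is where the generality of the curve enters.

\begin{lemma}\label{unstable}
Let $C$ be general of genus $g\geq g_0(k)$. For every $d$, the set of
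non-degenerate unstable pairs in $Q_d^\circ$ has $\delta\geq g/k^2$.
\end{lemma}

{\bf Proof.} The function $r(V')$ is submodular, so there is a largest
subspace $V_1$ minimizing $r(V')/\dim V'$. Call the minimum $a_1$. Let
$E_1\subset E$ be the subbundle generically generated by $V_1$, and put
$V_2=V/V_1$ and $E_2=E/E_1$. The pair $(E_1,V_1)$ is semistable, and every
non-zero $V'\subset V_2$ has $r(V')/\dim V'\geq a_1+1/k^2$ in $E_2$. These
two properties characterize $V_1$. As our pair is non-degenerate, both $E_1$
and the kernel $M_2$ of $V_2\ox\SO_C\to E_2$ are non-zero. By Corollary
\ref{slopes}(2) and (3), for large $g$ we have
\begin{equation}\label{gap}
 \mu(M_2^*\ox E_1)\geq g+g/(2k^2).
\end{equation}

Stratify by $\dim V_1$, $\rank E_1$ and $\deg E_1$. As for any
Harder-Narasimhan stratification, the strata are locally closed, and on each
of them $V_1$ and the two pairs vary continuously. Fix these data and a
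splitting of $V$. The pairs in $Q_d$ which induce them form the vector space
$$
 \Hom\bigl(E_1^*,(V_2^*\ox\SO_C)/E_2^*\bigr).
$$
The target has $M_2^*$ as its torsion-free quotient. Whether a homomorphism
gives a point of $Q_d^\circ$ depends only on its value at $p$. So each fibre
of the stratum is invariant under a group of translations of dimension at
least $\chi(M_2^*\ox E_1(-p))$. By \eqref{gap} this is at least $g/(2k^2)$.
Thus every fibre has $\delta\geq g/k^2$. \fin

{\bf Proof of Theorem \ref{lef}.} Let $G_d^\circ\subset G_d$ be the set where
$V\to E_p$ is onto. The semistable part of $Q_d^\circ$ is a principal
$PGL_k$-bundle over $G_d^\circ$, and $\delta(PGL_k)=k^2-1$. By the three
lemmas this semistable part has $\delta\geq\min\{x,g/k^2\}$, and it has
$\delta\geq\min\{kx,g/k^2\}$ if $r\leq s$. Since $x\geq\rho/k$, we get
\begin{align}
 \delta(G_d^\circ)&\geq\min\{\rho/k,\ g/k^2\}-k^2+1,\label{open1}\\
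 \delta(G_d^\circ)&\geq\min\{\rho-rs,\ g/k^2-k^2+1\}
 \qquad\text{if }r\leq s.\label{open2}
\end{align}

Let $P_\ell$ be the variety of lattices containing $\SO_{C,p}^{\oplus r}$ with
colength $\ell$. It is empty for $\ell<0$. Its Iwahori orbits are affine
cells, counted by the Gaussian binomial coefficient
$\binom{\ell+r-1}{r-1}_q$. So the number of cells of dimension $i$ does not
depend on $\ell$ for $\ell\geq i$. Twisting by $p$ embeds $P_{\ell-r}$ in
$P_\ell$ as a union of cells. Therefore
\begin{equation}\label{cells}
 \delta(P_\ell-P_{\ell-r})\geq\max\{2(\ell-r+1),0\}.
\end{equation}

Stratify $G_{d+r}-G_d$ by the length $\ell$ at $p$ of the cokernel of
$V\ox\SO_C\to E$. The $\ell$-th stratum is a bundle over
$G^\circ_{d+r-\ell}$ with fibre $P_\ell-P_{\ell-r}$ and connected structure
group. The Brill-Noether number of its base is $\rho+k(r-\ell)$. From
\eqref{open1} and \eqref{cells} we obtain
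$$
 \delta(G_{d+r}-G_d)\geq\min\{\rho/k,\ g/k^2\}-k^2+1 .
$$
If $r\leq s$ and $\rho>(r-1)(s-1)$, we also have $\delta(G_{d+r}-G_d)\geq2$.
This follows from \eqref{cells} for $\ell\geq r$. For $\ell<r$ it follows
from \eqref{open2}, since $\rho+k-rs\geq2$. The estimates hold over every
field, and they persist as $d$ grows. Hence the restrictions
\begin{equation}\label{stable}
 H^i(G_{d+nr},\Z)\to H^i(G_d,\Z),\qquad n\geq0,
\end{equation}
are isomorphisms in the range of (2). They are also isomorphisms for $i=0$
under the hypothesis of (1), provided that $r\leq s$.

Now we identify the limit. Let $\mathcal B$ be the product of $BGL_k$ and the
stack of bundles of rank $r$ and degree $d$. We identify the degrees $d$ and
$d+nr$ by twisting. The stack of semistable pairs is
$\mathcal G_d=G_d\times B\C^*$, and it maps to $\mathcal B$. Choose an open
substack $\mathcal U\subset\mathcal B$ of finite type which contains the
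image and whose complement has large codimension. For large $n$, the part
$\mathcal G'$ of $\mathcal G_{d+nr}$ over $\mathcal U$ is open in the vector
bundle with fibres $\Hom(V,H^0(E(np)))$. At a point of the complement some
$r$-dimensional subspace of $V$ has identically zero determinant. Evaluating
at many points of $C$, we see that the codimension of the complement tends to
infinity with $n$. So in the sequence
$$
 H^i(\mathcal B)\to H^i(\mathcal G_{d+nr})\to H^i(\mathcal G')
 \to H^i(\mathcal G_d)
$$
the composition of the first two maps is an isomorphism. By \eqref{stable},
so is the composition of the last two. Hence all three maps are isomorphisms.
By Atiyah and Bott \cite[\S2]{AB}, $\mathcal B$ is connected, its cohomology
is torsion-free, and its Poincar\'e series is the series in the statement
divided by $1-t^2$. This proves (2), and it proves (1) when $r\leq s$.

Finally let $r>s$. If $\rho>k^3$ then (1) follows from (2). Otherwise Theorem
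\ref{smooth} applies to $G(r,d',k)$ and $G(s,d',k)$ for all $d'\leq d$. In
$G(r,d,k)$ the pairs whose cokernel has length $n\geq1$ have dimension at most
$\rho-kn+rn<\rho$. So the surjective pairs are dense, and the same is true in
$G(s,d,k)$. Sending $V\ox\SO_C\to E$ to $V^*\ox\SO_C\to M^*$ preserves
semistability and identifies these two open sets. Since $G(s,d,k)$ is smooth
and connected, $G(r,d,k)$ is irreducible. \hfill $\Box$

\end{document}
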